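\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

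\title[Spectral uniqueness in spherical symmetry]{Spectral uniqueness for spherically symmetric manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth radial wave speed satisfying the Herglotz condition on a ball or an annulus of any dimension $n\geq2$ is determined, among all such speeds, by the Neumann spectrum of the Laplace--Beltrami operator. This was known along deformations, in dimension three and under non-degeneracy assumptions on periodic rays. Multiplicities are not needed, and a set of eigenvalues of density zero may be missing. The spectrum also determines the inner radius, a radial potential and Robin constants. In particular, the toroidal frequencies of a smooth planet determine its shear modulus and density up to a common factor. The proof uses a count of lattice points in place of a trace formula. We also show that the length spectrum does not determine the wave speed.
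\end{abstract}

\maketitle

\section{Introduction}

We show that one spectrum determines a radial wave speed. The manifold is $M=\{R\leq r\leq1\}\subset\R^n$, where $r$ is the distance to the origin, $n\geq2$ and $0\leq R<1$. It carries the metric $c^{-2}(r)e$, with $e$ Euclidean, and the Laplace--Beltrami operator $\Delta_c=c^n\nabla\cdot c^{2-n}\nabla$. We call the wave speed $c$ \emph{admissible} if it is a positive $C^\infty$ radial function on $M$ and satisfies the Herglotz condition
\[
\frac{\mathrm d}{\mathrm dr}\frac{r}{c(r)}>0,\qquad R\leq r\leq1 .
\]
For the reduction of spherically symmetric metrics to this conformal form, see~\cite[appendix C]{HIK}. Throughout, $\spec$ denotes the \emph{set} of eigenvalues, without multiplicities or angular orders.

De Hoop, Ilmavirta and Katsnelson~\cite[theorem 1.2]{HIK} proved that for $n=3$ a $C^1$ family of admissible speeds with constant Neumann spectrum is constant. They assume that the length spectrum is non-degenerate, and that up to rotation only countably many maximal geodesics have conjugate endpoints (the countable conjugacy condition). Under hypotheses of the same kind, they later extended this rigidity to speeds with jumps~\cite{HIK2}, and showed that an isospectral variation of the density vanishes to infinite order~\cite{HIK3}. All three results concern deformations. In~\cite[section 4.3]{HIK} it is conjectured that, under suitable geometric hypotheses, the length spectrum determines the manifold, and hence that the spectrum does.

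The closest uniqueness theorems that we know are for closed surfaces of revolution. Br\"uning and Heintze~\cite{BH} treat those with a mirror symmetry, and Zelditch~\cite{Z} treats analytic ones with one equator, a twist condition and simple length spectrum. On the Euclidean ball, Gobin, Gr\'ebert, Helffer and Nicoleau~\cite{GGHN} recover a radial potential from Dirichlet eigenvalues that come labelled by their angular orders. For recent work on the marked length spectrum of spheres of revolution and on deformations of Liouville tori, see~\cite{AM,HKLV}.

Our main results are the following two theorems.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $c$ and $\tilde c$ be admissible wave speeds on balls or annuli in $\R^n$ with inner radii $R,\tilde R\geq0$. If $\Delta_c$ and $\Delta_{\tilde c}$ have the same set of Neumann eigenvalues, then $R=\tilde R$ and $c=\tilde c$.
\end{theorem}

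An \emph{admissible operator} is $P=-\Delta_c+V$, where $c$ is admissible and $V$ is a real $C^\infty$ radial function on $M$. It is of \emph{Robin type} if on each boundary sphere we impose $\partial_rv=bv$ with a real constant $b$, which may depend on the sphere. It is of \emph{Dirichlet type} if we impose $v=0$ on the whole boundary.

\begin{theorem}\label{thm:general}
Let $P$ and $\tilde P$ be admissible operators of the same type in the same dimension $n\geq2$. Suppose that the symmetric difference of their spectra satisfies
\begin{equation}\label{eq:hyp}
\#\{\lambda\in\spec(P)\mathbin{\triangle}\spec(\tilde P);\ \lambda\leq\omega^2\}=o(\omega^2),\qquad\omega\to\infty .
\end{equation}
Then $R=\tilde R$, $c=\tilde c$, $V=\tilde V$, and the boundary conditions coincide.
\end{theorem}

Theorem~\ref{thm:main} is a special case. The proof shows that the number of distinct eigenvalues below $\omega^2$ is of order $\omega^2$ in every dimension, so \eqref{eq:hyp} says that the spectra differ in a set of density zero.

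The toroidal modes of a planet with shear modulus $\mu$ and density $\varrho$ correspond to the eigenfunctions of angular order $l\geq1$ of
\begin{equation}\label{eq:tor}
\varrho^{-1}(-\nabla\cdot\mu\nabla+r^{-1}\partial_r\mu),\qquad \partial_rv=r^{-1}v\text{ on }\partial M,
\end{equation}
in dimension three; see~\cite[section 2.3]{HIK}.

\begin{corollary}\label{cor:tor}
Among smooth positive radial $\mu$ and $\varrho$ for which $\sqrt{\mu/\varrho}$ is admissible, the set of toroidal eigenfrequencies determines $R$, and it determines $(\mu,\varrho)$ up to a common constant factor.
\end{corollary}

The length spectrum, that is, the set of lengths of periodic broken rays, is rigid under the Herglotz and countable conjugacy conditions~\cite[theorem 1.1]{HIK}. This rigidity cannot be improved to uniqueness, so the conjecture above needs further hypotheses.

\begin{theorem}\label{thm:lsp}
There are two admissible wave speeds on the ball which satisfy the countable conjugacy condition, have the same length spectrum, and define non-isometric manifolds.
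\end{theorem}

\begin{remark}
In theorems~\ref{thm:main} and~\ref{thm:general} nothing is assumed about conjugate points or periodic rays, and the two speeds need not be close or analytic. We do use smoothness, spherical symmetry and the Herglotz condition for both of them. The speeds with jumps of~\cite{HIK2} are not covered.
\end{remark}

The proof of theorem~\ref{thm:general} has three parts:
\begin{itemize}
\item Almost all eigenvalues are values of a symbol at the points of a planar lattice, up to rapidly decaying errors. Near the ray that glides along the outer boundary, the subleading term of this symbol blows up, and its level curves are not algebraic.
\item Outside a sparse set, equal eigenvalues of two operators have nearly equal subleading terms. This recovers the angular orders of most modes near the gliding ray, and the coefficients near the surface.
\item These labelled eigenvalues determine the coefficients at every depth.
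\end{itemize}

\subsection*{Outline of the proof}

Section~\ref{sec:rays} describes the symbol and states the coincidence estimate, proposition~\ref{prop:coin}. The lattice description of the spectrum of an integrable system is classical~\cite{CdV}, and Zelditch~\cite{Z} used subleading terms of the symbol to recover a metric. Section~\ref{sec:coin} proves the coincidence estimate with the determinant method of Bombieri and Pila~\cite{BP}, in a higher-dimensional form like that of~\cite{PW}. Section~\ref{sec:uniq} proves theorem~\ref{thm:general} and corollary~\ref{cor:tor}. Its last step uses complex angular momenta and Simon's local Borg--Marchenko theorem~\cite{S}, tools which are familiar from inverse problems on warped products; see for instance~\cite{DKN}. Appendix~\ref{app:airy} constructs the symbol, and appendix~\ref{app:lsp} proves theorem~\ref{thm:lsp}.

Operators are of Robin type except in section~\ref{sec:dir}, which gives the changes for the Dirichlet type. A tilde marks objects that belong to $\tilde P$.

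\section{Rays and Eigenvalues}\label{sec:rays}

\subsection{Separation of variables}

Put $x=-\log r$, $X=-\log R\in(0,\infty]$, $\rho=r/c$, $w=\rho^2$ and $a=\rho^{(n-2)/2}$. For a spherical harmonic $Y$ of degree $l$, the function $a^{-1}u(x)Y$ is an eigenfunction of $P$ when
\begin{equation}\label{eq:ode}
-u''+(\nu^2+q)u=\lambda wu,\qquad u'(0)=\beta_0u(0),\quad u'(X)=\beta_Xu(X),
\end{equation}
where
\[
\nu=l+\frac{n-2}2,\qquad q=\frac{a''}{a}-\frac{(n-2)^2}4+wV ,
\]
and $\beta_0,\beta_X$ are the boundary values of $a'/a-rb$. On the ball, the condition at $X$ is replaced by regularity at the origin, which gives $u,u'=O(e^{-\nu x})$. We write $L_\nu$ for the resulting self-adjoint operator in $L^2(w\dd x)$. The spectrum of $P$ is the union of the spectra of the $L_\nu$, and it is enough to recover $X,w,q,\beta_0,\beta_X$.

The Herglotz condition says that $w'<0$. On the ball, $c$ and $V$ are smooth functions of $r^2=e^{-2x}$, so
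\begin{equation}\label{eq:centre}
-w'\asymp w,\qquad q=O(w),\qquad (w''/w')'=O(w)\qquad\text{on }[0,\infty).
\end{equation}

\subsection{The action curve}

Let $p_0=1/c(1)$ and $p_R=R/c(R)$. A ray with angular momentum $p$ is \emph{diving} if $p_R<p<p_0$ and \emph{reflecting} if $0<p<p_R$. The value $p_0$ belongs to the gliding ray. Put $\cR=(0,p_0)\setminus\{p_R\}$ and
\[
S_0(p)=\frac1\pi\int_0^X(w-p^2)_+^{1/2}\dd x,\qquad T(p)=S_0(p)-pS_0'(p).
\]
The function $S_0$ is continuous and strictly decreasing on $[0,p_0]$, and $S_0(p_0)=0$. On $\cR$ it is smooth and $T\geq S_0>0$. If $x(w)$ is the inverse function of $w$, then for diving $p$
\begin{equation}\label{eq:abel}
S_0(p)=\frac1{2\pi}\int_{p^2}^{p_0^2}\frac{x(w)}{\sqrt{w-p^2}}\dd w .
\end{equation}

The map $(\Omega,p)\mapsto\Omega\cdot(p,S_0(p))$ is a diffeomorphism of $(0,\infty)\times\cR$ onto an open cone $\cC\subset\R^2$. We write points of $\cC$ as $z=(\nu,k)$ and the inverse map as $(\Omega(z),p(z))$. Since $\Omega$ is homogeneous of degree one and its unit level curve is the graph of $S_0$, the Hessian of $\Omega^2$ is invertible wherever $S_0''\neq0$.

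\subsection{Quantization}

Extend $w$ and $q$ smoothly past the finite endpoints, keeping $w'<0$. If $R>0$, let the extension of $w$ reach negative values. Then $Q=w-p^2$ has a unique zero $x_p$ for each $p\in\cR$. The following lemma is proved in appendix~\ref{app:airy}.

\begin{lemma}\label{lma:wkb}
There is a function $s(p,h)\sim\sum_{j\geq0}h^{2j}S_j(p)$, smooth in $(p,h^2)$ near $\cR\times\{0\}$, with the following properties.
\begin{enumerate}
\item[(a)] Let $p=\nu/\omega$ stay in a compact subset of $\cR$. Suppose that $\omega s(p,1/\omega)$ lies in $\Z+\frac14$ if $p$ is diving, and in $\Z$ if $p$ is reflecting. Then $L_\nu$ has an eigenvalue $\omega^2+O(\omega^{-\infty})$.
\item[(b)] For small $\sigma=p_0-p>0$ we have $S_j=\sigma^{3/2-3j}s_j(\sigma)$, with $s_j$ smooth up to $\sigma=0$. The numbers $s_0(0)$ and $s_1(0)$ are positive, and $\sum_js_j(0)t^j$ has radius of convergence zero.
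\item[(c)] We have $\pi S_1=\Theta_1(0,p)$ for diving $p$ and $\pi S_1=\Theta_1(0,p)-\Theta_1(X,p)$ for reflecting $p$, where for $x\in\{0,X\}$
\begin{equation}\label{eq:theta1}
\Theta_1(x,p)=\frac{7\abs{w'}}{48\,Q^{3/2}}-\Bigl(\beta_x+\frac{w''}{24w'}\Bigr)\frac1{Q^{1/2}}-\frac12\int_x^{x_p}\frac{q_*}{Q^{1/2}}
\end{equation}
and $q_*=q+\frac1{12}(w''/w')'$.
\end{enumerate}
\end{lemma}

Let $z=(\nu,k)$ be large, with $p(z)$ in a compact subset of $\cR$. Since $\partial_\omega(\omega S_0(\nu/\omega))=T>0$, the equation
\begin{equation}\label{eq:level}
k=\omega s(\nu/\omega,1/\omega)
\end{equation}
has a unique solution with $\omega/\Omega(z)$ near $1$. We put $\Lambda(z)=\omega^2$ and
\[
I=2S_1/T .
\]
We also regard $I$ as the function $I(p(z))$ on $\cC$, homogeneous of degree zero. The implicit function theorem gives
\begin{equation}\label{eq:symbol}
N^{-2}\Lambda(Ny)=\Omega(y)^2-N^{-2}I(y)+O(N^{-4}),\qquad N\to\infty,
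\end{equation}
with all derivatives, uniformly for $y$ in compact subsets of $\cC$. The large parameter $N$ is always allowed to be real.

Let $\cZ$ be the set of $z\in\cC$ with $\nu\in\Z+\frac{n-2}2$, and with $k\in\Z+\frac14$ or $k\in\Z$ according as $p(z)$ is diving or reflecting. Thus $\cZ\subset\frac14\Z^2$. For large $z\in\cZ$ as above, let $\lambda(z)$ be an eigenvalue of $L_\nu$ nearest to $\Lambda(z)$. By lemma~\ref{lma:wkb}(a),
\begin{equation}\label{eq:lambda}
\lambda(z)=\Lambda(z)+O(\abs z^{-\infty}).
\end{equation}
Since $\lambda(z)^{1/2}=\Omega(z)+O(1/\abs z)$ and $\partial_k\Omega=1/T$, different such points with the same $\nu$ give different eigenvalues.

\begin{lemma}\label{lma:most}
For every $\eta>0$ there is a compact $K\subset\cR$ such that, for large $\omega$, all but at most $\eta\omega^2$ points of $\spec(P)\cap(-\infty,\omega^2]$ have the form $\lambda(z)$ with $z\in\cZ$ and $p(z)\in K$.
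\end{lemma}

\begin{proof}
Let $\mathcal N_\nu$ count the eigenvalues of $L_\nu$ up to $\omega^2$. By the min--max principle, $\mathcal N_\nu$ is non-increasing in $\nu$, and it is $O(\omega)$ by comparison with the radial eigenvalues of the Euclidean Laplacian. For fixed $p>0$ and $\nu\geq p\omega$, Neumann bracketing for $-\partial_x^2+q-\omega^2(w-p^2)$ gives the usual Weyl bound $\mathcal N_\nu\leq\omega S_0(p)+o(\omega)$. Taking upper Riemann sums, we get
\[
\sum_\nu\mathcal N_\nu\leq\omega^2\int_0^{p_0}S_0\dd p+o(\omega^2).
\]
The integral is the area of $\{z\in\cC;\ \Omega(z)\leq1\}$. Choose $K$, a union of at most two intervals, so that the part of this region with $p(z)\notin K$ has area less than $\eta/2$. The set $\cZ$ has density one, and the pairs $(\nu,\lambda(z))$ with $p(z)\in K$ are distinct. They therefore account for all but $\eta\omega^2$ of the pairs $(\nu,\lambda)$ counted by the sum.
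\end{proof}

\subsection{The symbol near the gliding ray}

The first property we need is that $I$ distinguishes rays close to the gliding ray from each other and from all other rays.

\begin{lemma}\label{lma:I}
If $I_*$ is large, then $J=\{p\in\cR;\ I(p)>I_*\}$ is an interval $(p_*,p_0)$ of diving values on which $S_0''>0$ and $I'>0$, and $I(J)=(I_*,\infty)$. Moreover $p_*\to p_0$ as $I_*\to\infty$.
\end{lemma}

\begin{proof}
By lemma~\ref{lma:wkb}(b), the functions $\sigma^{1/2}S_0''$, $\sigma^{-1/2}T$ and $\sigma^2I$ are smooth and positive near $\sigma=0$. It remains to bound $I$ from above on $\cR\cap(0,p_0-\eta]$ for each $\eta>0$. There $T\geq S_0(p_0-\eta)>0$, so it suffices to bound $S_1$ from above.

The integrals in \eqref{eq:theta1} equal $\int(q_*/\abs{w'})(w-p^2)^{-1/2}\dd w$. They are bounded uniformly in $p$; on the ball this uses \eqref{eq:centre}. Hence $\Theta_1(0,p)$ is bounded for $p\leq p_0-\eta$. If $R>0$, then $\Theta_1(X,p)$ is bounded below on $(0,p_R)$, because its most singular term is positive.
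\end{proof}

The second property is that the level curves \eqref{eq:level} are not algebraic, in a quantitative sense. Let $W_D(p,h)$ be the Wronskian, in the variable $p$, of the $\binom{D+2}2$ functions $p^as(p,h)^b$ with $a,b\geq0$ and $a+b\leq D$.

\begin{lemma}\label{lma:wronskian}
For each $D$ there is $p_D<p_0$ such that every open subinterval of $(p_D,p_0)$ contains an open interval on which
\begin{equation}\label{eq:wronskian}
\abs{W_D(p,h)}\geq h^{j_0}
\end{equation}
for some integer $j_0\geq0$ and all small $h>0$.
\end{lemma}

\begin{proof}
Consider $s^*=\sum_js_j(0)\sigma^{3/2-3j}$ in the differential field $\R((\sigma^{-1/2}))$ of formal Laurent series. A formal series that is algebraic over $\R(\sigma)$ converges for large $\sigma$, by Puiseux's theorem. So lemma~\ref{lma:wkb}(b) shows that the series $\sigma^a(s^*)^b$ are linearly independent over $\R$, which is the field of constants. Their Wronskian is therefore a non-zero series. It has the form $\sigma^\gamma\sum_jC_j\sigma^{-3j}$, where $\gamma$ depends only on $D$.

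Replacing $p$ by $\sigma$ in the definition of $W_D$ changes at most its sign. Multiplying and differentiating the series in lemma~\ref{lma:wkb}(b), we find that the Taylor series of $W_D$ in $h$ is
\[
\pm\sigma^\gamma\sum_jh^{2j}\sigma^{-3j}f_j(\sigma),\qquad f_j\text{ smooth},\quad f_j(0)=C_j .
\]
Thus some $f_j$ has no zero for $p$ in an interval $(p_D,p_0)$. Given a subinterval, take the least $j$ for which $f_j$ does not vanish identically on it. Shrink the subinterval so that $\sigma$ and $f_j$ are bounded away from zero. Then \eqref{eq:wronskian} holds with $j_0=2j+1$.
\end{proof}

\subsection{The coincidence estimate}

Fix $\eps=1/2000$ and a positive integer $D$ so large that
\begin{equation}\label{eq:D}
\binom{D+4}4\geq2(4D/\eps)^3 .
\end{equation}

\begin{definition}
A closed rectangle $B\subset\cC$ with non-empty interior is \emph{regular} if $S_0''\neq0$ and \eqref{eq:wronskian} holds on a neighbourhood of $p(B)$.
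\end{definition}

\begin{proposition}\label{prop:coin}
Let $P$ and $\tilde P$ be any two admissible operators, possibly equal. Let $B\subset\cC$ be a regular rectangle and let $\tilde B\subset\tilde\cC$ be compact. Then all but $O(N^{2-\eps})$ points $z\in\cZ\cap NB$ have the following property: for every $\tilde z\in\tilde\cZ\cap N\tilde B$ with $\tilde\lambda(\tilde z)=\lambda(z)$,
\begin{equation}\label{eq:match}
\abs{I(z)-\tilde I(\tilde z)}\leq N^{-3/2}.
\end{equation}
\end{proposition}

No regularity is required of $\tilde B$. This is why the main theorems need no assumption on conjugate points.

\section{Proof of the Coincidence Estimate (proposition~\ref{prop:coin})}\label{sec:coin}

We show that most coincidences come in large groups on which $z$ is an affine function of $\tilde z$, and that $I$ is invariant under such affine maps up to a small error. With $j_0$ from \eqref{eq:wronskian}, put
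\[
m=\binom{D+2}2,\qquad A=\max\{4D,\ m(j_0+3)\},\qquad H=N^{10\eps}=N^{1/200}.
\]
Implied constants may depend on the operators, $B$, $\tilde B$ and $j_0$, and $N$ is large. By \eqref{eq:lambda} it suffices to study the set
\[
E=\bigl\{(z,\tilde z)\in(NB\times N\tilde B)\cap\tfrac14\Z^4;\ \abs{\Lambda(z)-\tilde\Lambda(\tilde z)}\leq N^{-A}\bigr\}.
\]

Cover $E$ by $O(N^{4\eps})$ cubes of side $N^{1-\eps}$ that meet it, and fix one such cube $U$. We will discard $O(N^2H^{-1/2})=O(N^{2-5\eps})$ points $z$ and prove \eqref{eq:match} for every pair in $E\cap U$ whose first entry was not discarded. Summing over the cubes then proves the proposition.

By \eqref{eq:level}, every real point of $U$ with $\abs{\Lambda(z)-\tilde\Lambda(\tilde z)}\leq3N^{-A}$ satisfies
\begin{equation}\label{eq:graph}
k=\omega s(\nu/\omega,1/\omega)+O(N^{-A}),\qquad\omega=\tilde\Lambda(\tilde z)^{1/2}\asymp N .
\end{equation}
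Here $\nu/\omega$ is within $o(1)$ of $p(B)$.

We use the following standard facts about semialgebraic sets~\cite{vdD}. \emph{Bounded complexity} means that the number and degrees of the defining polynomials are $O(1)$; their coefficients are arbitrary. A set defined from such sets by a fixed first-order formula again has bounded complexity, and it has $O(1)$ connected components. A semialgebraic function on the plane is $C^2$ off a closed semialgebraic set of dimension at most one. The boundary of a planar set of bounded complexity lies on an algebraic curve of degree $O(1)$. Finally, a curve of degree $O(1)$ meets $O(L)$ of the squares and vertices of an $L\times L$ grid.

\subsection{An auxiliary polynomial}

\begin{lemma}\label{lma:det}
There is a non-zero real polynomial $\Pi(z,\tilde z)$ of degree at most $D$ that vanishes on $E\cap U$.
\end{lemma}

\begin{proof}
Let $d=\binom{D+4}4$ and $t=4D/\eps$. Take any $d$ points of $E\cap U$, and form the $d\times d$ matrix of the values at these points of the monomials in $(z,\tilde z)/N$ of degree at most $D$. Its determinant is either zero or at least $(4N)^{-Dd}$ in absolute value.

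By \eqref{eq:graph}, $k/N$ is within $O(N^{-A})$ of a function of the three variables $(\nu,\tilde z)/N$ whose derivatives of each order are $O(1)$. These variables range over a cube of side $N^{-\eps}$. By Taylor's formula, each monomial agrees on $E\cap U$, up to $O(N^{-4D})$, with a polynomial of degree less than $t$ in these three variables. So our matrix is the sum of a bounded matrix of rank at most $t^3\leq d/2$ and a matrix with entries $O(N^{-4D})$. Its determinant is $O(N^{-2Dd})$, and hence zero.

As the $d$ points were arbitrary, the monomials are linearly dependent on $E\cap U$.
\end{proof}

Let $Z$ be the set of $\tilde z$ for which $\Pi(\cdot,\tilde z)$ vanishes identically. It lies on a curve of degree at most $D$, so it contains $O(N)$ points of $N\tilde B\cap\frac14\Z^2$. For each of them we count the partners $z$ as Jarn\'ik~\cite{J} did. By \eqref{eq:graph} the partners have distinct first coordinates. For three partners with $\nu_1<\nu_2<\nu_3$, the second divided difference of $k$ with respect to $\nu$ has absolute value $\asymp1/N$, since $S_0''\neq0$. It is also a fraction with denominator $O((\nu_3-\nu_1)^3)$. Thus $\nu_3-\nu_1\gtrsim N^{1/3}$, and there are $O(N^{2/3})$ partners. We discard all of them, $O(N^{5/3})$ points in total.

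\subsection{Reduction to graphs}

\begin{lemma}\label{lma:graphs}
There are $O(1)$ semialgebraic maps $\phi\colon\R^2\to\R^2$ of bounded complexity, with $\abs\phi=O(N)$, such that every $(z,\tilde z)\in E\cap U$ with $\tilde z\notin Z$ satisfies $\abs{z-\phi(\tilde z)}\leq1/N$ for one of them.
\end{lemma}

\begin{proof}
By \eqref{eq:symbol}, a Taylor polynomial $\Pi_1$ of degree $O(1)$ approximates $\Lambda(z)-\tilde\Lambda(\tilde z)$ within $N^{-A}$ on $U$. The set
\[
Y=\{(z,\tilde z)\in U;\ \Pi=0,\ \abs{\Pi_1}\leq2N^{-A},\ \tilde z\notin Z\}
\]
has bounded complexity and contains the pairs in question. Its points satisfy \eqref{eq:graph}.

Fix $\tilde z$ with non-empty fibre $Y_{\tilde z}$, and let $\omega$ be as in \eqref{eq:graph}. Let $\Pi^*$ be the polynomial $y\mapsto\Pi(\omega y,\tilde z)$, scaled so that its largest coefficient has absolute value one. The function
\[
f(p)=\Pi^*(p,s(p,1/\omega))
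\]
has bounded derivatives of each order, and $f(\nu/\omega)=O(N^{-A})$ for $z\in Y_{\tilde z}$. The Wronskian matrix has bounded entries, so by \eqref{eq:wronskian} its inverse is $O(N^{j_0})$. Therefore
\begin{equation}\label{eq:lower}
\max_{0\leq i<m}\abs{f^{(i)}(p)}\gtrsim N^{-j_0}\qquad\text{for all $p$ near $p(B)$}.
\end{equation}

Suppose that the values $\nu/\omega$ with $z\in Y_{\tilde z}$ fill an interval of length $\ell=N^{-j_0-3}$. Since $N^{-A}\leq\ell^m$, the Taylor polynomial of $f$ of degree $m-1$ at an endpoint is $O(\ell^m)$ on this interval. Rescaling the interval to unit length gives $f^{(i)}=O(\ell^{m-i})=O(\ell)$ at that endpoint for all $i<m$, which contradicts \eqref{eq:lower}.

So the projection of $Y_{\tilde z}$ to the $\nu$-axis consists of $O(1)$ intervals or points, each of length $O(N^{-2})$. By \eqref{eq:graph} the same is true of the projection to the $k$-axis. For each pair of indices $(i,j)$, let the coordinates of $\phi(\tilde z)$ be the left endpoints of the $i$th component of the first projection and of the $j$th component of the second. Put $\phi(\tilde z)=0$ if either component does not exist. These maps have the required properties.
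\end{proof}

\subsection{Affine pieces}

Fix one of the maps $\phi=(\phi_1,\phi_2)$. Each $\tilde z$ has at most one partner $z\in\frac14\Z^2$ with $\abs{z-\phi(\tilde z)}\leq1/N$.

Call a point \emph{bad} if $\phi$ is not $C^2$ near it, or if a first partial derivative exceeds $H^{1/2}$ or a second partial derivative exceeds $H/N$ in absolute value there. The bad set has bounded complexity. We claim that its area in a square of side $O(N)$ is $O(N^2H^{-1/2})$. Only the points near which $\phi$ is $C^2$ matter for this. On a line parallel to the $i$th axis, those with $\abs{\partial_i\phi_a}>H^{1/2}$ form $O(1)$ intervals. Each has length $O(NH^{-1/2})$, because $\phi_a=O(N)$. On a line parallel to the $j$th axis, those with $\abs{\partial_i\phi_a}\leq H^{1/2}$ and $\abs{\partial_j\partial_i\phi_a}>H/N$ form $O(1)$ intervals, each of length at most $2NH^{-1/2}$. Fubini's theorem gives the claim.

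Cover $N\tilde B$ by a grid of $O(N^2/H^2)$ squares of side $H$. A square that meets the bad set either lies in it or meets its boundary, and $O(N/H)$ squares do the latter. Hence the squares that meet the bad set contain $O(N^2H^{-1/2}+NH)$ lattice points. We discard their partners.

Let $\Sigma$ be one of the other squares, and put
\[
E_\Sigma=\{(z,\tilde z)\in E\cap U;\ \tilde z\in\Sigma,\ \abs{z-\phi(\tilde z)}\leq1/N\}.
\]
The points $z$ that occur in $E_\Sigma$ lie in a disc of radius $O(H^{3/2})$. If they are collinear, or if the points $\tilde z$ lie on an algebraic curve of degree at most $7$, then there are $O(H^{3/2})$ points $z$, and we discard them. Over all squares this removes $O(N^2H^{-1/2})$ points. Nothing more will be discarded, and we now assume that neither case occurs.

\begin{lemma}\label{lma:affine}
There is an affine map with $z=G\tilde z+g$ on $E_\Sigma$, $\norm G=O(H^{1/2})$ and $\norm{G^{-1}}=O(H^{5/2})$. The function
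\[
f(\xi)=\Lambda(G\xi+g)-\tilde\Lambda(\xi)
\]
and its first and second derivatives are $O(N^{-5})$ at every $\tilde z$ that occurs in $E_\Sigma$.
\end{lemma}

\begin{proof}
On $E_\Sigma$ we have $z=\phi^0(\tilde z)+O(H^3/N)$, where $\phi^0$ is the affine Taylor polynomial of $\phi$ at the centre of $\Sigma$. For any four pairs in $E_\Sigma$, the determinant with rows $(\tilde z_i-\tilde z_0,\nu_i-\nu_0)$, $i=1,2,3$, is therefore $O(H^5/N)$. It lies in $\frac1{64}\Z$, so it vanishes. The same holds with $k$ in place of $\nu$. As the points $\tilde z$ are not collinear, $z=G\tilde z+g$ on $E_\Sigma$ for some $G$ and $g$.

Three non-collinear points $\tilde z$ show that $G=\mathrm d\phi^0+O(H^4/N)=O(H^{1/2})$. Three non-collinear points $z$ span a triangle of area at least $1/32$, which is the image of a triangle in $\Sigma$. Hence $\abs{\det G}\gtrsim H^{-2}$, and the bound on $G^{-1}$ follows.

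By \eqref{eq:symbol}, the eighth derivatives of $f$ are $O(H^4N^{-6})$ on $\Sigma$. Fix a pair $(z_0,\tilde z_0)\in E_\Sigma$. Since $\abs f\leq N^{-A}$ at the points $\tilde z$ of $E_\Sigma$, the Taylor polynomial of $f$ of degree $7$ at $\tilde z_0$ is $O(H^{12}N^{-6})$ at all of them. They lie on no curve of degree at most $7$, so we can choose $36$ of them for which the matrix $((\tilde z_i-\tilde z_0)^\alpha)_{\abs\alpha\leq7}$ is invertible. Since $\sum\abs\alpha=168$, its determinant is at least $4^{-168}$ in absolute value and its cofactors are $O(H^{168})$. By Cramer's rule the Taylor coefficients are $O(H^{180}N^{-6})=O(N^{-5})$.
\end{proof}

\subsection{An affine invariant}

For a $2$-jet $(a,b,C)$, consisting of a value, a gradient and an invertible Hessian, put
\[
\cI(a,b,C)=a-\tfrac12\,b\cdot C^{-1}b .
\]
This is the critical value of the quadratic Taylor polynomial, and
\[
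\cI(a,G^Tb,G^TCG)=\cI(a,b,C)
\]
for invertible $G$. If the jet is that of a function homogeneous of degree two at a point $y$, then Euler's identities give $C^{-1}b=y$ and $\cI=0$. The differential of $\cI$ at such a jet is
\[
(\dot a,\dot b,\dot C)\mapsto\dot a-\dot b\cdot y+\tfrac12\,y\cdot\dot Cy .
\]
On the jet at $y$ of a function homogeneous of degree zero, this equals $\dot a$.

\begin{proof}[Proof of proposition~\ref{prop:coin}]
Let $(z,\tilde z)\in E\cap U$, where $z$ was not discarded. This pair lies in a set $E_\Sigma$ to which lemma~\ref{lma:affine} applies. Let $(a,b,C)$ be the jet of $N^{-2}\Lambda(N\,\cdot)$ at $z/N$. Since $B$ is regular, $C^{-1}=O(1)$. By \eqref{eq:symbol} and the identities above,
\[
\cI(a,b,C)=-N^{-2}I(z)+O(N^{-4}).
\]

Put $\mathbf j=(a,G^Tb,G^TCG)$, and let $\mathbf j_0$ and $\mathbf j_1$ be the jets of $\tilde\Omega^2$ and $\tilde I$ at $\tilde z/N$. Lemma~\ref{lma:affine} and \eqref{eq:symbol} give
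\[
\mathbf j=\mathbf j_0-N^{-2}\mathbf j_1+O(N^{-4}).
\]
The Hessian of $\mathbf j$ has inverse $O(H^5)$. So all jets within $O(N^{-2})$ of $\mathbf j$, including $\mathbf j_0$, are bounded and have Hessians with inverse $O(H^5)$. The first and second derivatives of $\cI$ are $O(H^{15})$ at these jets. Expanding at $\mathbf j_0$ gives
\[
\cI(\mathbf j)=-N^{-2}\tilde I(\tilde z)+O(H^{15}N^{-4}).
\]
The two values of $\cI$ are equal. Hence $I(z)-\tilde I(\tilde z)=O(H^{15}N^{-2})$, which implies \eqref{eq:match}.
\end{proof}

\section{Proof of Spectral Uniqueness}\label{sec:uniq}

From now on $P$ and $\tilde P$ satisfy \eqref{eq:hyp}.

\subsection{Recovery of the angular orders}

Choose $I_*$ so large that lemma~\ref{lma:I} holds for both operators, and that $J=(p_*,p_0)$ and $\tilde J$ lie in the intervals of lemma~\ref{lma:wronskian}. Let $\cC_J=\{z\in\cC;\ p(z)\in J\}$. Every non-empty open subset of $\cC_J$ contains a regular rectangle.

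The pair $(\Omega,I)$ maps $\cC_J$ diffeomorphically onto $(0,\infty)\times(I_*,\infty)$, and likewise for $\tilde P$. So there is a diffeomorphism $\Psi\colon\cC_J\to\tilde\cC_{\tilde J}$, homogeneous of degree one, with
\[
\tilde\Omega\circ\Psi=\Omega,\qquad\tilde I\circ\Psi=I .
\]

\begin{lemma}\label{lma:partner}
Let $B\subset\cC_J$ be a regular rectangle. For all but $o(N^2)$ points $z\in\cZ\cap NB$ there is $\tilde z\in\tilde\cZ\cap\tilde\cC_{\tilde J}$ with $\tilde\lambda(\tilde z)=\lambda(z)$ and $\abs{\tilde z-\Psi(z)}\leq N^{-1/3}$.
\end{lemma}

\begin{proof}
Suppose that $z\in NB$ and $\tilde z\in N\tilde B$, with $\tilde B\subset\tilde\cC$ compact, have equal eigenvalues and satisfy \eqref{eq:match}. Since $\min_BI>I_*$, the point $\tilde z/N$ lies in a compact subset of $\tilde\cC_{\tilde J}$. By \eqref{eq:symbol} and \eqref{eq:lambda} we also have $\Omega(z/N)-\tilde\Omega(\tilde z/N)=O(N^{-2})$. Therefore
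\begin{equation}\label{eq:close}
\tilde z=\Psi(z)+O(N^{-1/2}).
\end{equation}

First apply proposition~\ref{prop:coin} and this observation to the pair $(P,P)$, with $\tilde B=B$. In this case \eqref{eq:close} reads $\tilde z=z+O(N^{-1/2})$, which forces $\tilde z=z$. So $z\mapsto\lambda(z)$ is injective on $\cZ\cap NB$ after $O(N^{2-\eps})$ points are removed.

Now let $\eta>0$. The values $\lambda(z)$ are of order $N^2$. By this injectivity, \eqref{eq:hyp} and lemma~\ref{lma:most} for $\tilde P$, there is a compact $\tilde B\subset\tilde\cC$ with the following property: for large $N$, all but $\eta N^2$ points $z\in\cZ\cap NB$ satisfy $\lambda(z)=\tilde\lambda(\tilde z)$ for some $\tilde z\in\tilde\cZ\cap N\tilde B$. Proposition~\ref{prop:coin} for the pair $(P,\tilde P)$ gives \eqref{eq:close} with $O(N^{2-\eps})$ further exceptions. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

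\begin{lemma}\label{lma:identity}
The map $\Psi$ is the identity. If $B\subset\cC_J$ is a regular rectangle, then $\lambda(z)$ is an eigenvalue of both $L_\nu$ and $\tilde L_\nu$ for all but $o(N^2)$ points $z=(\nu,k)\in\cZ\cap NB$.
\end{lemma}

\begin{proof}
Let $B\subset\cC_J$ be regular, and let $e_1,e_2$ be the standard basis. For large $N$ there is $z$ such that $z$, $z+e_1$ and $z+e_2$ all satisfy the conclusion of lemma~\ref{lma:partner}. Their partners differ by integer vectors. Hence
\[
\mathrm d\Psi(z/N)e_i=\Psi(z+e_i)-\Psi(z)+O(1/N)
\]
is within $o(1)$ of $\Z^2$. By compactness, $\mathrm d\Psi$ is an integer matrix at some point of $B$. Such points are thus dense in the connected set $\cC_J$, so $\mathrm d\Psi$ is a constant integer matrix. By homogeneity $\Psi$ is linear. Exchanging the two operators shows that $\Psi\in GL_2(\Z)$.

The map $\Psi$ sends the graph of $S_0$ over $J$ to that of $\tilde S_0$ over $\tilde J$. Letting $I\to\infty$ gives $\Psi(p_0,0)=(\tilde p_0,0)$. As $\Psi$ also preserves the positivity of $k$, we get $\tilde p_0=p_0$ and $\Psi(\nu,k)=(\nu+bk,k)$ with $b\in\Z$. This means that $\tilde S_0(p+bS_0(p))=S_0(p)$ on $J$. By lemma~\ref{lma:wkb}(b), this identity expands to
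\[
\tilde s_0(0)\sigma^{3/2}-\tfrac32b\,s_0(0)\tilde s_0(0)\sigma^2+O(\sigma^{5/2})=s_0(0)\sigma^{3/2}+O(\sigma^{5/2}).
\]
So $b=0$. Now $\abs{\tilde z-z}\leq N^{-1/3}$ in lemma~\ref{lma:partner}, and hence $\tilde z=z$.
\end{proof}

\subsection{Uniqueness near the surface}

\begin{lemma}\label{lma:surface}
Let $w(x_*)=p_*^2$. Then $x_*<\min(X,\tilde X)$, $\beta_0=\tilde\beta_0$, and $(w,q)=(\tilde w,\tilde q)$ on $[0,x_*]$.
\end{lemma}

\begin{proof}
By lemma~\ref{lma:identity} we have $J=\tilde J$, and $S_0=\tilde S_0$ and $I=\tilde I$ on $J$. Abel inversion of \eqref{eq:abel} shows that $w$ and $\tilde w$ have the same inverse function on $[p_*^2,p_0^2]$. So $w=\tilde w$ on $[0,x_*]$, and $x_*<\min(X,\tilde X)$ because $p_*$ is close to $p_0$. Next, $S_1=\tilde S_1$ on $J$, and \eqref{eq:theta1} gives
\[
\frac{\beta_0-\tilde\beta_0}{\sqrt{p_0^2-p^2}}+\frac12\int_0^{x_p}\frac{q-\tilde q}{\sqrt{w-p^2}}\dd x=0,\qquad p\in J .
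\]
Letting $p\to p_0$ gives $\beta_0=\tilde\beta_0$. A second Abel inversion gives $q=\tilde q$ on $[0,x_*]$.
\end{proof}

\subsection{Continuation to the interior}

For $x_0<X$, the Weyl function at $x_0$ is $\mathfrak m(\lambda,\nu)=u'(x_0)$. Here $u\in H^1(x_0,X)$ solves the differential equation in \eqref{eq:ode} with $u(x_0)=1$, and satisfies the condition at $X$ if $X<\infty$. For $x_0=X<\infty$ we put $\mathfrak m=\beta_X$.

\begin{lemma}\label{lma:weyl}
Fix $x_0<X$ and $C>1$. Consider complex $(\lambda,\nu)$ with $\abs\nu$ large, such that $F=\nu^2+q-\lambda w$ satisfies $\Re F\geq\abs\nu^2/C$ and $\abs F\leq C\abs\nu^2$ on $(x_0,X)$. Then $u$ exists and is unique, $\mathfrak m$ is holomorphic near $(\lambda,\nu)$, and $\abs{\mathfrak m}\asymp\abs\nu$.
\end{lemma}

\begin{proof}
Give $H^1(x_0,X)$ the norm $\norm u_\nu^2=\norm{u'}^2+\abs\nu^2\norm u^2$. We have $\abs\nu\sup\abs u^2\lesssim\norm u_\nu^2$. So the form
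\[
\mathfrak a(u,v)=\int_{x_0}^X(u'\bar v'+Fu\bar v)\dd x-\beta_Xu(X)\bar v(X),
\]
without the last term if $X=\infty$, is uniformly bounded and coercive. The Lax--Milgram lemma gives existence, uniqueness and holomorphy. For every $v$ with $v(x_0)=1$ we have $\mathfrak a(u,v)=-\mathfrak m$. Taking $v=u$ gives $\abs{\mathfrak m}\asymp\norm u_\nu^2\gtrsim\abs\nu$. Taking $v=(1-\abs\nu(x-x_0))_+$ gives $\abs{\mathfrak m}\lesssim\abs\nu^{1/2}\norm u_\nu$, and so $\abs{\mathfrak m}\lesssim\abs\nu$.
\end{proof}

We need the following case of the local Borg--Marchenko theorem.

\begin{theorem}[{Simon~\cite[theorem 1.2]{S}}]\label{thm:simon}
For $j=1,2$, let $q_j$ be a bounded real potential on $(0,b_j)$, with a Robin or Dirichlet condition at $b_j$ if $b_j<\infty$. Let $u_j$ be the non-trivial $L^2$ solution of $-u''+q_ju=-\nu^2u$ that satisfies this condition. If $0<a<\min(b_1,b_2)$ and
\[
u_1'(0)/u_1(0)-u_2'(0)/u_2(0)=O(e^{-2a\nu})\qquad\text{as }\nu\to+\infty,
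\]
then $q_1=q_2$ almost everywhere on $(0,a)$.
\end{theorem}

\begin{proof}[Proof of theorem~\ref{thm:general} for the Robin type]
Let $x_0$ be the supremum of all $x\leq\min(X,\tilde X)$ such that $(w,q)=(\tilde w,\tilde q)$ on $[0,x)$. By lemma~\ref{lma:surface}, $x_0\geq x_*$. If $x_0=\infty$ we are done, so assume $x_0<\infty$. Let $f=\mathfrak m-\tilde{\mathfrak m}$ be the difference of the Weyl functions at $x_0$. We claim that for some $a>0$
\begin{equation}\label{eq:decay}
f(\lambda,N)=O(e^{-2aN}),\qquad\lambda\in\{0,1\},\quad N\to+\infty .
\end{equation}

By homogeneity there is a regular rectangle $B=[1,1+\eta_0]\times[k_1,k_2]$ in $\cC_J$. Choose $p_*<p_1<p_2<\min p(B)$. Beyond $x_0$ we have $w,\tilde w\leq p_*^2$. By lemma~\ref{lma:weyl}, for large real $\nu$ the function $f(\cdot,\nu)$ is therefore holomorphic and $O(\nu)$ on the disc $\abs\lambda\leq\nu^2/p_1^2$.

Every common eigenvalue of $L_\nu$ and $\tilde L_\nu$ in this disc is a zero of $f(\cdot,\nu)$. Indeed, the two eigenfunctions are proportional on $[0,x_0]$, because $\beta_0=\tilde\beta_0$. They do not vanish at $x_0$, by the uniqueness in lemma~\ref{lma:weyl} or by the Robin condition.

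Lemma~\ref{lma:identity} now shows that, for all but $o(N)$ of the values $\nu\in\Z+\frac{n-2}2$ in $[N,(1+\eta_0)N]$, the function $f(\cdot,\nu)$ has at least $(k_2-k_1)N/2$ distinct zeros in $(0,\nu^2/p_2^2)$. Divide by the Blaschke factors of these zeros for the disc, and apply the maximum principle. For $\abs\lambda\leq1$ each factor has modulus at most $p_1^2/p_2^2+o(1)$. So there is $\gamma>0$ such that
\begin{equation}\label{eq:nodes}
\abs{f(\lambda,\nu)}\leq e^{-\gamma N},\qquad\lambda\in\{0,1\},
\end{equation}
for these values of $\nu$.

Next we interpolate in $\nu$, with $\lambda\in\{0,1\}$ fixed. On the complex disc $\abs{\nu-N}\leq N/2$ we have $\Re\nu^2\geq\abs\nu^2/2$, so $f(\lambda,\cdot)$ is holomorphic and $O(N)$ there. Let $\eta=\min(\eta_0,\frac16,\frac\gamma4)$. Choose nodes $\nu_0<\dots<\nu_d$ in $[N,(1+\eta)N]$ that have integer differences and satisfy \eqref{eq:nodes}, with $d\geq\eta N/2$. The Lagrange interpolation polynomial of $f(\lambda,\cdot)$, evaluated at $N$, has modulus at most
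\[
e^{-\gamma N}\sum_{i=0}^d\frac{(\eta N)^d}{i!\,(d-i)!}=e^{-\gamma N}\frac{(2\eta N)^d}{d!}\leq e^{-\gamma N/2}.
\]
The interpolation error at $N$ is
\[
\frac1{2\pi\ii}\oint_{\abs{\xi-N}=N/2}\frac{f(\lambda,\xi)}{\xi-N}\prod_{i=0}^d\frac{N-\nu_i}{\xi-\nu_i}\dd\xi=O(N2^{-d}).
\]
This proves \eqref{eq:decay}.

Suppose $x_0<\min(X,\tilde X)$. After decreasing $a$, theorem~\ref{thm:simon} gives $q-\lambda w=\tilde q-\lambda\tilde w$ on $(x_0,x_0+a)$ for $\lambda=0$ and $\lambda=1$. This contradicts the definition of $x_0$. If $x_0$ equals only one of $X$ and $\tilde X$, then one Weyl function is constant and the other has modulus $\asymp N$, which contradicts \eqref{eq:decay}. So $x_0=X=\tilde X$, and \eqref{eq:decay} gives $\beta_X=\tilde\beta_X$.
\end{proof}

This also proves theorem~\ref{thm:main}.

\subsection{Dirichlet conditions and toroidal modes}\label{sec:dir}

\begin{proof}[Proof of theorem~\ref{thm:general} for the Dirichlet type]
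By remark~\ref{rmk:dir}, lemma~\ref{lma:wkb} holds with $\Z-\frac14$ in place of $\Z+\frac14$, with $s_1(0)<0$, and with $-5$ in place of $7$ and no term $\beta_x$ in \eqref{eq:theta1}. We change $\cZ$ accordingly. Lemma~\ref{lma:I} then holds for $-I$, which we use to define $J$ and $\Psi$. The proofs up to lemma~\ref{lma:surface} are otherwise the same.

In lemma~\ref{lma:weyl} we use the $H^1$ functions that vanish at $X$ and omit the boundary term. In the last step, the case $x_0<\min(X,\tilde X)$ is excluded as before, and if $x_0=X=\tilde X$ we are done. Suppose, say, that $x_0=X<\tilde X$. A common eigenvalue from lemma~\ref{lma:identity} then gives an eigenfunction of $\tilde L_\nu$ that vanishes at $x_0$. This contradicts the uniqueness in lemma~\ref{lma:weyl}.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:tor}]
Put $c=\sqrt{\mu/\varrho}$ and $\psi=\sqrt{\mu c}$. The substitution $v\mapsto\psi v$ turns \eqref{eq:tor} into an admissible operator $P=-\Delta_c+V$ of Robin type. The order $l=0$ contributes $O(\omega)$ eigenvalues below $\omega^2$. So by theorem~\ref{thm:general} the toroidal frequencies determine $R$, $c$, $V$ and the boundary conditions of $P$.

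The linear function $r\cos\theta$ lies in the kernel of \eqref{eq:tor}, so $\psi r\cos\theta$ lies in the kernel of $P$. The radial equation for $l=1$ and the condition at $r=1$ then determine $\psi$ up to a constant factor. Finally, $\mu=\psi^2/c$ and $\varrho=\mu/c^2$.
\end{proof}

\appendix

\section{Airy expansion}\label{app:airy}

We prove lemma~\ref{lma:wkb} by Cherry's method of uniform approximation~\cite{C}. We take the following facts from~\cite[section 9.8]{DLMF}. For $y>0$,
\[
(\Bi+\ii\Ai)(-y)=(\pi\vartheta'(y))^{-1/2}e^{\ii(\vartheta(y)+\pi/4)},
\]
and the phase of the derivative of this function is $\varphi=\vartheta+\arctan(\vartheta''/(2\vartheta'^2))$ up to a constant. As $y\to\infty$ there are expansions, which may be differentiated,
\[
\vartheta\sim\sum_ja_jy^{3/2-3j},\qquad\varphi\sim\sum_jb_jy^{3/2-3j},
\]
with $a_0=b_0=\frac23$, $a_1=-\frac5{48}$ and $b_1=\frac7{48}$. With $c_j=(6j-1)!!/(j!\,96^j)$, the expansions of the two moduli say that
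\[
\frac{y^{1/2}}{\vartheta'}\sim\sum_jc_j(-y)^{-3j},\qquad\frac{y^{1/2}}{\varphi'}\sim\sum_j\frac{1+6j}{1-6j}\,c_j(-y)^{-3j}.
\]
Both series diverge for every $y$. Hence $\sum a_jt^j$ and $\sum b_jt^j$ have radius of convergence zero.

\subsection*{Approximate solutions}

Let $x$ range over the extended interval and $p$ over a neighbourhood of $(0,p_0]$. We write $\{\zeta,x\}=\zeta'''/\zeta'-\frac32(\zeta''/\zeta')^2$ and solve
\begin{equation}\label{eq:cherry}
\zeta\zeta'^2+\tfrac12h^2\{\zeta,x\}=Q-h^2q
\end{equation}
by a formal series $\sum h^{2j}\zeta_j(x,p)$. Since $Q$ has a simple zero, the equation $\zeta_0\zeta_0'^2=Q$ has a smooth solution $\zeta_0=\kappa Q$ with $\kappa>0$ and $\zeta_0'<0$. It is given by $\frac23\abs{\zeta_0}^{3/2}=\abs{\int_x^{x_p}\abs Q^{1/2}}$, and $\kappa=\abs{w'}^{-2/3}$ where $Q=0$. In the coordinate $t=\zeta_0$, the equation for $\zeta_j$ is $\zeta_j+2t\partial_t\zeta_j=F_j$, where $F_j$ is smooth and depends on the earlier terms. It has the smooth solution $\zeta_j=\int_0^1F_j(v^2t)\dd v$.

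By Borel's lemma there is a real function $\zeta$, smooth in $(x,p,h^2)$, with this Taylor series. It satisfies \eqref{eq:cherry} up to $O(h^\infty)$ on compact sets. Therefore
\[
U=\abs{\zeta'}^{-1/2}(\Bi+\ii\Ai)(-h^{-2/3}\zeta)
\]
satisfies $h^2U''+(Q-h^2q)U=O(h^\infty)U$, with a real factor on the right.

Where $Q>0$, put $\Phi=h\vartheta(h^{-2/3}\zeta)$. This function is smooth in $(x,p,h^2)$ up to $h=0$, and
\[
\Phi\sim\sum_ja_jh^{2j}\zeta^{3/2-3j}\sim\sum_jh^{2j}\Phi_j,\qquad\Phi_0=\int_x^{x_p}Q^{1/2}.
\]
We have $U=\pi^{-1/2}h^{1/6}\abs{\Phi'}^{-1/2}e^{\ii(\Phi/h+\pi/4)}$. For real $\beta$, the argument of $U'-\beta U$ is thus $\Theta/h-\pi/4$ modulo $\pi$, where
\begin{equation}\label{eq:Theta}
\Theta=\Phi+h\arctan\Bigl(h\,\frac{2\beta\Phi'+\Phi''}{2\Phi'^2}\Bigr)\sim\sum_jh^{2j}\Theta_j .
\end{equation}
We take $\beta=\beta_0$ at $x=0$ and $\beta=\beta_X$ at $x=X$. We define $\pi s=\Theta|_{x=0}$ for diving $p$, and $\pi s=\Theta|_{x=0}-\Theta|_{x=X}$ for reflecting $p$. In both cases $s(p,0)=S_0(p)$.

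\begin{proof}[Proof of lemma~\ref{lma:wkb}]
(a) Let $h=1/\omega$. In the diving case, the hypothesis says that $\Im U$ satisfies the boundary condition at $0$. Let $u=\chi\Im U$, where $\chi\in C_c^\infty([0,X))$ equals one near $[0,x_p]$ for all the diving $p$ considered. On the support of $\chi'$, the function $\Im U$ and its derivative are exponentially small. In the reflecting case, the hypothesis says that $u=\Im(e^{\ii\alpha}U)$ satisfies both boundary conditions for some real $\alpha$. In either case $u$ lies in the domain of $L_\nu$, $\norm u\gtrsim h^{1/6}$ and $\norm{(L_\nu-\omega^2)u}=O(h^\infty)$. The spectral theorem gives the claim.

(b) Let $\mathcal F$ be the algebra of formal series $\sum_jf_j(x,p)(h^2Q^{-3})^j$ with coefficients smooth on $\{Q\geq0\}$. It is closed under $Q\partial_x$, and under real powers of series with $f_0>0$. The ideal $Q\mathcal F$ is also preserved by $Q\partial_x$. We have $\zeta/Q\in\kappa+Q\mathcal F$. Hence $\Phi\in Q^{3/2}\mathcal F$, $\Phi'\in Q^{1/2}\mathcal F$ and $\Phi''\in Q^{-1/2}\mathcal F$, and then $\Theta\in Q^{3/2}\mathcal F$ by \eqref{eq:Theta}.

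Computing modulo $Q\mathcal F$, we see that the coefficients of $Q^{-3/2}\Theta$ at a point with $Q=0$ depend only on the value of $w'$ there. So we may find them in the case where $w$ is affine, $q=0$ and $\beta=0$. In that case $\zeta=\abs{w'}^{-2/3}Q$ and $\Theta=h\varphi(h^{-2/3}\zeta)$ exactly. It follows in general that $Q^{3j-3/2}\Theta_j$ is smooth up to $Q=0$, where it equals $b_j\abs{w'}^{2j-1}$. At $x=0$ we have $Q=\sigma(2p_0-\sigma)$, and so
\[
\pi s_j(0)=b_j\abs{w'(0)}^{2j-1}(2p_0)^{3/2-3j}.
\]
The properties of the $b_j$ now give (b).

(c) The equation for $U$ gives $\Phi'^2+\frac12h^2\{\Phi,x\}=Q-h^2q+O(h^\infty)$. Hence
\[
\Phi_1'=\frac q{2Q^{1/2}}+\frac{w''}{8Q^{3/2}}-\frac{5w'^2}{32Q^{5/2}},
\]
and so
\begin{equation}\label{eq:Phi1}
\Phi_1=\frac{5w'}{48\,Q^{3/2}}-\frac{w''}{24w'Q^{1/2}}-\frac12\int_x^{x_p}\frac{q_*}{Q^{1/2}} .
\end{equation}
Indeed, the two sides of \eqref{eq:Phi1} have the same derivative. Both are $Q^{-3/2}$ times a function smooth up to $Q=0$, which a non-zero constant is not. By \eqref{eq:Theta}, $\Theta_1=\Phi_1-\beta Q^{-1/2}-\frac14w'Q^{-3/2}$, and this is \eqref{eq:theta1}.
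\end{proof}

\begin{remark}\label{rmk:dir}
For Dirichlet conditions we use the argument $\Phi/h+\pi/4$ of $U$ itself, and take $\Theta=\Phi$. The same proof applies. The diving condition becomes $\omega s\in\Z-\frac14$, the $a_j$ replace the $b_j$, and \eqref{eq:Phi1} replaces \eqref{eq:theta1}.
\end{remark}

\section{Two balls with the same length spectrum}\label{app:lsp}

Here $R=0$ and $c(1)=1$, and we write $S$ for $S_0$. A maximal geodesic with angular momentum $p\in(0,1)$ subtends the angle $-2\pi S'(p)$ and has length $2\pi T(p)$; see~\cite[section 2.1]{HIK}. So $j$ such segments close up after $i$ turns exactly when $i+jS'(p)=0$, and their total length is then $2\pi(ip+jS(p))$. In other words, the lengths of the non-radial periodic rays are the numbers
\begin{equation}\label{eq:lengths}
2\pi\,\xi\cdot z,\qquad z\in\operatorname{graph}S,\quad\xi\in\Z_{>0}^2\text{ normal to the graph at }z .
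\end{equation}
The radial rays add the multiples of $4\pi S(0)$. The contribution of an arc of the graph to \eqref{eq:lengths} does not change if the arc is reflected in the diagonal.

If the zeros of $S''$ in $(0,1)$ are isolated, then the countable conjugacy condition holds. For conjugacy within the plane of the ray, this is shown in~\cite[section 4.2]{HIK}. Conjugacy normal to that plane requires $2S'\in\Z$, which then also happens only countably often.

\begin{proof}[Proof of theorem~\ref{thm:lsp}]
We describe a speed by giving $x$ as a function of $\rho\in(0,1]$. The speed is admissible if $x(1)=0$, $x'<0$, and $x+\log\rho$ is a smooth function of $\rho^2\in[0,1]$. Let $\mathcal S$ be the set of the corresponding functions $S$. It is convex, because $S$ depends linearly on $x$. Inverting \eqref{eq:abel} gives the Herglotz--Wiechert formula and its derivative:
\begin{equation}\label{eq:HW}
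x(\rho)=-2\int_\rho^1\frac{S'(p)}{\sqrt{p^2-\rho^2}}\dd p,\qquad\rho x'(\rho)=-2\int_\rho^1\frac{pS''(p)}{\sqrt{p^2-\rho^2}}\dd p .
\end{equation}
Adding $f\in C_c^\infty(\frac1{16},\frac14)$ to $S$ changes $x$ by a smooth function of $\rho^2$, as the substitution $p^2=\rho^2+v^2$ shows. The change in $x'$ is $O(\norm f_{C^2})$. So $\mathcal S$ is stable under small perturbations of this kind.

Let $S_e(p)=\pi^{-1}(\sqrt{1-p^2}-p\arccos p)$, which belongs to $c=1$. Choose a function $S_a$ on $[\frac1{16},1]$, smooth with $S_a''>0$ on $[\frac1{16},1)$, that equals $1/(64p)$ on $[\frac1{16},\frac14]$ and $S_e$ near $1$. This is possible because the chord from $(\frac14,\frac1{16})$ to $(1,0)$ has slope $-\frac1{12}$, strictly between the end slopes $-\frac14$ and $0$. Then \eqref{eq:HW} defines a smooth $x$ with $x'<0$ on $[\frac1{16},1]$. Extend it to $(0,1]$ with $x'<0$ and with $x+\log\rho$ constant near $0$. This extends $S_a$ to an element of $\mathcal S$.

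Take $\chi\in C_c^\infty(\frac1{16},\frac14)$ equal to one on $[\frac1{12},\frac3{16}]$, and put
\[
S_b=(1-t)S_a+tS_e+t\chi(S_a-S_e).
\]
For small $t>0$ we have $S_b\in\mathcal S$ and $S_b''>0$ on $[\frac1{16},1)$. By Sard's theorem we can choose $t$ so that $-t/(1-t)$ is a regular value of $S_a''/S_e''$. Then the zeros of $S_b''$ in $(0,1)$ are isolated. Over $[\frac1{12},\frac3{16}]$ the graph of $S_b$ is an arc of the hyperbola $64pS=1$, and this arc is symmetric in the diagonal.

Let $S=S_b+f$ with a small non-zero $f\in C_c^\infty(\frac1{12},\frac18)$. Define $\tilde S$ by reflecting the part of the graph of $S$ over $[\frac1{12},\frac3{16}]$ in the diagonal. Then $\tilde S=S_b+\tilde f$ with a small $\tilde f\in C_c^\infty(\frac18,\frac3{16})$. So $S$ and $\tilde S$ are distinct elements of $\mathcal S$, and their second derivatives have the same zeros as $S_b''$. The two speeds are therefore distinct and admissible, and they satisfy the countable conjugacy condition. Their length spectra agree by \eqref{eq:lengths} and because $S(0)=\tilde S(0)$. By theorem~\ref{thm:main} their Neumann spectra differ, so the two manifolds are not isometric.
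\end{proof}

\end{document}
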